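# Attractors of unbounded dimension for the Navier–Stokes and atmospheric vorticity equations under a generic forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional vorticity equation driven by a steady force and a uniform mean current, and damped by viscosity, Ekman friction or both. It includes the Navier–Stokes equations and the inviscid Charney–DeVore equation without topography. The weak form of a conjecture of Kolmogorov asserts that the largest dimension of a minimal attractor grows with the Reynolds number. It is proved that, for each forcing in a residual set of smooth forcings, this dimension is unbounded as the Reynolds number tends to infinity. The attractors bifurcate from parallel flows with many critical modes. Without viscosity the equation has no smoothing, and the compactness needed for the bifurcation comes from the Lagrangian formulation.

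**Keywords:** Navier–Stokes equations, Ekman friction, minimal attractor, Kolmogorov's conjecture, Lagrangian formulation

**Mathematics Subject Classification:** 35B32, 35B41, 35Q30, 37D45, 76E05

## 1. Introduction

In his seminar of 1958–59, Kolmogorov proposed that turbulence reflects attractors whose dimension increases with the Reynolds number. Arnold [2] and Arnold and Khesin [3, Chapter I] record this as a conjecture on minimal attractors. Its weak form concerns the largest of their dimensions, and its strong form the smallest.

The classical lower bounds of Babin and Vishik [4] and Liu [13] concern the global attractor. They count unstable directions of a steady state, and leave open whether typical solutions converge to equilibria. A chaotic invariant set for Kolmogorov forcing, at one value of the viscosity, was recently obtained in [22]. Vakulenko [20] realized hyperbolic dynamics in convection models by Poláčik's method [15], and Torres de Lizaur [19] did so for the Euler equations on manifolds of high dimension. In those works the source or the manifold changes with the desired dynamics, whereas the conjecture keeps the forcing fixed. To our knowledge, no forcing was known for which minimal attractors have unbounded dimension.

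We consider the equation
$$\partial_t\omega+(c+\nabla\times\psi)\cdot\nabla\omega=\varepsilon(\nu\Delta\omega-\kappa\omega+g),\qquad \omega=\Delta\psi, \tag{1.1}$$
on $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$, where $\nabla\times\psi=(-\partial_2\psi,\partial_1\psi)$. The constants $\nu,\kappa\ge0$ are fixed and not both zero, and $1/\varepsilon$ is the Reynolds number. The forcing consists of the mean current $c\in\mathbb R^2$ and a function $g$ in the Fréchet space $\dot C^\infty$ of smooth functions with zero mean.

For $\kappa=0$, (1.1) is the Navier–Stokes system with prescribed mean velocity. For $\kappa>0$, the vector $\kappa c$ is the mean of the body force. For $\nu=0$, (1.1) is the form of the Charney–DeVore equation [5] studied by Chen [6], with a general force. Dividing the velocity by $\sqrt\varepsilon$ and rescaling time gives an equation with a fixed force and dissipation $\sqrt\varepsilon(\nu\Delta-\kappa)$.

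Equation (1.1) defines a continuous semiflow on the vorticities of zero mean in $H^2$. A *stable set* is a nonempty compact invariant set that is Lyapunov stable. An *attractor* is a stable set that attracts a neighbourhood of itself.

**Theorem 1.1.** *Let $\nu,\kappa\ge0$ and $\nu+\kappa>0$. For every $(c,g)$ in a residual subset of $\mathbb R^2\times\dot C^\infty$ there is a sequence $\varepsilon_d\to0$ with the following property. For $\varepsilon=\varepsilon_d$, equation (1.1) has an attractor in which every stable set contains a topological disc of dimension $d$.*

By Zorn's lemma, an attractor contains a minimal intersection of attractors, which is a minimal attractor in the sense of Ruelle [16]. Such a set is stable, as is any smaller attractor. The theorem therefore proves the weak conjecture for generic forcing, along a sequence of Reynolds numbers. It makes no claim for all large Reynolds numbers, for almost every $c$, or for $c=0$. The directions of $c$ that we obtain are very well approximated by rational ones.

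The analysis starts from Chen's treatment [6] of steady bifurcation, which builds on Wolansky [21]. Near a parallel flow, particle trajectories separate more slowly than friction damps the vorticity. Integration along trajectories then leaves only compact terms. We use this idea for time-dependent solutions, together with the continued fractions of [6, 14].

Three other ideas are borrowed. Averaging by a fast mean current was used for stabilization in [7]. Passing from rational directions to generic ones goes back to Anosov and Katok [1]. The slow–fast realization of vector fields follows [15, 20].

Below, $\|\cdot\|_s$ is the $H^s$ norm and $B(a,b)=(\nabla\times\Delta^{-1}a)\cdot\nabla b$. After rescaling $\varepsilon$ and $g$, we assume that either $\nu=1$, or $\nu=0$ and $\kappa=1$.

Section 2 gives the Lagrangian estimates. Section 3 constructs parallel flows with prescribed critical wavenumbers. Section 4 studies the bifurcation from these flows and proves Theorem 1.1.

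## 2. Lagrangian formulation in a moving frame

Fix $c\ne0$ parallel to a primitive vector $p\in\mathbb Z^2$. Rotate to coordinates $(x,y)$ with $x$ along $c$. The frequencies $(\alpha,n)$ of $\mathbb T^2$ lie in $|p|^{-1}\mathbb Z^2$ and include $|p|\mathbb Z^2$. For a fixed *wavenumber* $\alpha$, the frequency $n$ runs through a coset of $|p|\mathbb Z$. Functions of $y$ alone have period $\ell=2\pi/|p|$. Let $\Pi$ denote the average along $x$.

Let $Z$ be smooth with $\Pi Z=0$. Let $U=U_\varepsilon(y)$ converge in $C^\infty$ to $U_0$ as $\varepsilon\to0$, and let $\bar U$ be its mean. Put
$$\Omega=-U',\qquad G=(\nu\Delta-\kappa)(Z+\Omega)-B(Z+\Omega,Z+\Omega),\qquad r=G-\Pi G.$$
We consider (1.1) with any forcing $(c',g')$ such that
$$|c'-c|+\|g'-c\cdot\nabla Z+\varepsilon\Pi G\|_{C^3}<\varepsilon^2. \tag{2.1}$$
With $c_\varepsilon=c-\varepsilon\bar Ue_x$ and $\tau=\varepsilon t$, substitute
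$$\omega(\mathbf x,t)=\varepsilon\,[Z(\mathbf x)+\Omega(y)+w(\mathbf x-c_\varepsilon t,\tau)].$$
This gives
$$\partial_\tau w=Lw-B(w+Z_\varepsilon,w)-B(w,Z_\varepsilon)-b\cdot\nabla w+r_\varepsilon+O(\varepsilon), \tag{2.2}$$
$$Lw=(\nu\Delta-\kappa)w-U\partial_xw+U''\partial_x\Delta^{-1}w.$$
Here $b=(c'-c)/\varepsilon$, the last term of (2.2) is a given function of size $O(\varepsilon)$ in $C^3$, and $Z_\varepsilon=Z(\mathbf x+c_\varepsilon\tau/\varepsilon)$. The function $r_\varepsilon$ is defined in the same way. Since $\Pi Z=\Pi r=0$,
$$Z_\varepsilon\text{ and }r_\varepsilon\text{ are }\tau\text{-derivatives of functions of size }O(\varepsilon)\text{ in every }C^k(\mathbb T^2). \tag{2.3}$$

**Lemma 2.1.** *There are $R,\delta,C>0$ such that the following holds for small $\varepsilon$. If $\|w(0)\|_2\le R$ and $\|w\|_0\le\delta$ on $[0,\tau]$, then*
$$w(\tau)=w'+w'',\qquad \|w'\|_2\le Ce^{-\tau/2},\qquad \|w''\|_{5/2}\le R/2.$$

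*Proof.* For $\nu=1$ this is parabolic smoothing, since the coefficients of (2.2) are bounded uniformly in $\varepsilon$.

Let $\nu=0$. Then $w$ is damped at rate one and transported by
$$Ue_x+\nabla\times\Delta^{-1}Z_\varepsilon+v,\qquad v=b+\nabla\times\Delta^{-1}w.$$
Its source is $r_\varepsilon-B(w,\Omega+Z_\varepsilon)+O(\varepsilon)$. While $\|w\|_{3/2}\le\delta_1\le1$, this source is bounded in $H^{5/2}$, and $\|v\|_{5/2}\le C(\delta_1+\varepsilon)$.

Let $Y_\tau$ be the flow of the first two fields, started at any time. By (2.3) and integration by parts in the flow equation and its variational equations, $Y_\tau$ converges in $C^\infty$ to
$$(x,y)\mapsto(x+\tau U_0(y),y),$$
uniformly for bounded $\tau$. Composition with this map or its inverse has norm at most $C(1+\tau)^3$ on $H^s$, $0\le s\le3$.

In the Lagrangian coordinates of $Y_\tau$, only transport by the image of $v$ remains. On a fixed interval $[0,\tau_1]$ it changes the $H^2$ and $H^{5/2}$ norms by at most a factor two, provided $\delta_1$ and $\varepsilon$ are small. On that interval the damped transport operator therefore has norm at most $C(1+\tau)^3e^{-\tau}$, with $C$ independent of $\tau_1$. Taking $\tau_1$ large and iterating gives the bound $Ce^{-\tau/2}$ for all $\tau$.

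Duhamel's formula now gives the decomposition, with $R$ determined by the bound on the source. Finally, $\|w\|_{3/2}\le\|w\|_0^{1/4}\|w\|_2^{3/4}<\delta_1$ for small $\delta$, which closes the continuity argument. ∎

The difference of two solutions $w_1,w_2$ satisfies
$$\partial_\tau q=Lq-B(w_1+Z_\varepsilon,q)-B(q,w_2+Z_\varepsilon)-b\cdot\nabla q. \tag{2.4}$$
Let $\mathcal U(\tau)$ be the solution operator of (2.4) over any time interval of length $\tau$. Let $L_0$ be the operator $L$ for $U_0$.

**Lemma 2.2.** *As $\varepsilon+\sup_\tau(\|w_1\|_{3/2}+\|w_2\|_{3/2})\to0$,*
$$\|\mathcal U(\tau)-e^{\tau L_0}\|_{L^2\to L^2}\le2e^{-\tau}+o(1),$$
*uniformly for bounded $\tau$.*

*Proof.* Damped transport along an area-preserving flow, with or without diffusion, has norm at most $e^{-\tau}$ on $L^2$ functions of zero mean. The remaining term of (2.4) is compact:
$$\|B(q,\Omega+Z_\varepsilon+w_2)\|_0\le C\|q\|_{-1/2}. \tag{2.5}$$
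In particular, $\mathcal U(\tau)$ is uniformly bounded.

For smooth $q_0$, property (2.3) shows that $e^{\tau L_0}q_0$, plus a smooth corrector of size $O(\varepsilon)$, solves (2.4) up to $o(1)$ in $L^2$. By density, $\mathcal U(\tau)\to e^{\tau L_0}$ strongly.

Next, let the initial data tend weakly to zero. The solutions are bounded in $L^2$ and equicontinuous in $H^{-2}$, hence precompact in $C_\tau H^{-1/2}$. Every limit solves $\partial_\tau q=L_0q$ with zero data, so it vanishes. By (2.5),
$$\|q(\tau)\|_0\le e^{-\tau}\|q(0)\|_0+o(1).$$
The same holds for $e^{\tau L_0}$. Any sequence of unit vectors has a subsequence that is the sum of a fixed vector and a weakly null sequence of limiting norm at most one. The lemma follows. ∎

Estimate (2.5) also shows that the essential spectral radius of $e^{\tau L_0}$ is at most $e^{-\tau}$. Exponential stability is therefore decided by eigenvalues.

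## 3. Linear spectral analysis of parallel flows

The operator $L$ preserves each wavenumber, and the wavenumbers $\alpha$ and $-\alpha$ are conjugate. The wavenumber zero is stable.

**Theorem 3.1.** *Let $\mathcal K_0$ be a finite set of positive integers. There are arbitrarily large $S\in|p|\mathbb Z$ and smooth profiles $U$ such that, with $\mathcal K=S\mathcal K_0$:*

*(i) The only eigenvalue of $L$ with $\operatorname{Re}\lambda\ge0$ is zero. It is algebraically simple at each wavenumber in $\pm\mathcal K$ and absent at all others.*

*(ii) If $\lambda_\alpha(U)$ denotes the continuation of this eigenvalue, then the differential of $U\mapsto(\lambda_\alpha)_{\alpha\in\mathcal K}\in\mathbb C^{\mathcal K}$ is onto.*

Throughout the proof, $\alpha>0$ and $\sigma=\lambda+\kappa$.

*Proof for $\nu=0$.* If $\operatorname{Re}\sigma>0$, generalized eigenfunctions have the form $e^{i\alpha x}U''\xi$. The operator $L+1$ acts on $\xi\in L^2(|U''|dy)$ as
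$$H_\alpha\xi=-i\alpha U\xi-i\alpha(\alpha^2-\partial_y^2)^{-1}(U''\xi).$$
On the line, $\alpha(\alpha^2-\partial_y^2)^{-1}$ has kernel $\frac12e^{-\alpha|y-y'|}$. On the circle its kernel is the corresponding quasi-periodic sum. In both cases Howard's semicircle theorem [11] gives
$$\operatorname{Re}\sigma\le\tfrac\alpha2(\max U-\min U). \tag{3.1}$$

*One layer.* Let $V$ be a mollification, at a scale less than $1/4$, of $\max(-\frac12,\min(y,\frac12))$. Then $V''$ consists of two bumps of masses $\pm1$. The action of each bump on itself is skew-adjoint, so
$$\operatorname{Re}\langle H_\alpha\xi,\xi\rangle\le\tfrac12e^{-\alpha/2}\|\xi\|^2. \tag{3.2}$$
Hence $\operatorname{Re}\sigma\le1/10$ unless $1/5\le\alpha\le4$.

The eigenvalues are the zeros of
$$\det\big(1+i\alpha(\alpha^2-\partial_y^2)^{-1}V''(\sigma+i\alpha V)^{-1}\big).$$
This Fredholm determinant is analytic in $(\alpha,\sigma)$ and converges locally uniformly as the mollification is removed. The limit gives Rayleigh's relation
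$$4\sigma^2=e^{-2\alpha}-(1-\alpha)^2.$$
The right side has one positive critical point. It is a nondegenerate maximum, at which $\sigma>1/6$. By Hurwitz's theorem we can fix $V$ so that the largest growth rate is attained at just one wavenumber $\alpha_*$, by just one eigenvalue $\sigma(\alpha_*)$. This eigenvalue is simple, and $(\operatorname{Re}\sigma)''(\alpha_*)<0$.

*Several layers.* Choose disjoint arcs with centres $y_a$, $a\in\mathcal K_0$. On these arcs put
$$U=h_a\big[v_a+s_aV((y-y_a)/h_a)\big],\qquad h_a=\alpha_*/(Sa).$$
Join the constant end values by functions of size $O(1/S)$ in $C^\infty$. In isolation, layer $a$ has the eigenvalue
$$\lambda=-1-i\alpha h_av_a+s_a\sigma(\alpha h_a). \tag{3.3}$$
Choose $s_a,v_a$ so that it vanishes at $\alpha=Sa$.

By (3.1), the wavenumbers $\alpha\le c_1S$ are stable for some $c_1>0$. For larger $\alpha$, the kernel formula splits $H_\alpha$, up to $O(e^{-c_2S})$, into the single-layer operators and an operator on the joining arcs. The latter is skew-adjoint up to $O(1/S)$. By (3.2), all $\alpha\ge C_1S$ are stable for some $C_1$.

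In the remaining compact range of $\alpha/S$, an eigenvalue with $\operatorname{Re}\lambda\ge0$ can occur only when $\alpha/S$ is near some $a$. It is then simple and equals (3.3) up to $O(e^{-c_2S})$. The error is analytic in the parameters $s_a,v_a$, so its derivatives obey the same bound. The implicit function theorem gives exponentially small corrections that make every $\lambda_{Sa}$ zero, and it gives (ii). All other wavenumbers are at least $1/|p|$ away from $Sa$. For them,
$$\operatorname{Re}\lambda\le-c_3S^{-2}+O(e^{-c_2S})<0.\qquad∎$$

For $\nu=1$ we modulate Kolmogorov's flow $\sqrt2\cos y$ at its critical amplitude. Its Floquet stability and long-wave expansion were studied in [9, 17]. We prove the statements that we need.

**Lemma 3.1.** *Let $\xi>0$, $\beta\in\mathbb R$ and $\operatorname{Re}\sigma\ge0$. Put $\rho_j=\xi^2+(j+\beta)^2$ and $e_j=1-1/\rho_j$. Then*
$$(\sigma+\rho_j)x_j+\tfrac{i\xi}{\sqrt2}(e_{j-1}x_{j-1}+e_{j+1}x_{j+1})=0,\qquad j\in\mathbb Z, \tag{3.4}$$
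*has no nonzero solution in $\ell^2$.*

*Proof.* We may assume $0\le\beta\le1/2$. Then $e_{-1}\ge e_0$, and $e_j>0$ for $j\ne0,-1$. Put
$$X_j=(\operatorname{Re}\sigma+\rho_j)|e_j||x_j|^2,\qquad \vartheta_j=\xi^2|e_j|/(8\rho_j).$$
Multiply (3.4) by $e_j\bar x_j$ and take real parts. Sum over $\mathbb Z$, over $j\ge1$ and over $j\le-2$. Since $e_j/\rho_j\le1/4$, we obtain
$$\sum_j\operatorname{sgn}(e_j)X_j=0,\qquad \sum_{j\ge1}X_j\le\vartheta_0X_0,\qquad \sum_{j\le-2}X_j\le\vartheta_{-1}X_{-1}. \tag{3.5}$$
A nonzero solution thus requires $e_0<0$.

The two tails are solved by the continued fractions
$$D_{\pm j}=\sigma+\rho_{\pm j}+\frac{\xi^2e_{\pm j}e_{\pm(j+1)}}{2D_{\pm(j+1)}},\qquad j\ge1,$$
for which $\operatorname{Re}D_j\ge\rho_j$ whenever $e_j\ge0$. If $D_{-1}\ne0$, the central equation becomes
$$\sigma+\rho_0=\tfrac12\xi^2|e_0|\Big(\frac{e_1}{D_1}+\frac{e_{-1}}{D_{-1}}\Big). \tag{3.6}$$
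It suffices to bound the real part of the bracket by $2\rho_0$, because $\xi^2(1-\rho_0)<\rho_0$. We have
$$e_1+e_{-1}\le\rho_1+\rho_{-1}-2=2\rho_0,$$
which settles the case $e_{-1}\ge0$.

Let $e_{-1}<0$, so that $\rho_0<2\beta$. Since $\rho_{-1}\ge1/4$, we have $\vartheta_{-1}\le3/8$. Then (3.5) forces $\vartheta_0\ge1$. This gives $\rho_0\le1/9$ and, since $\rho_0^2\ge4\xi^2\beta^2$, also $\beta^2\le1/32$. Consequently
$$e_1\le4\beta,\qquad |e_{-1}|\le\min(3\beta,\tfrac12),\qquad |D_{\pm1}-\sigma-\rho_{\pm1}|\le|e_{\pm1}|/72,$$
and $\operatorname{Re}D_{-1}\ge2/3$. By (3.6), $|\sigma+\rho_0|\le1/2$.

The arguments of $D_1$, $D_{-1}$ and $D_1-D_{-1}$ are therefore smaller in modulus than $\pi/6$, $\pi/4$ and $\pi/12$. Hence $\operatorname{Re}D_{-1}^{-1}>\operatorname{Re}D_1^{-1}$. The real part of the bracket is at most $(e_1+e_{-1})\operatorname{Re}D_1^{-1}\le2\rho_0$. ∎

*Proof of Theorem 3.1 for $\nu=1$.* For large $K\in|p|\mathbb Z$, take
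$$U=KR(y)\cos Ky+K^{-1/2}v(y),\qquad R=\sqrt2\Big(1+\frac{m(y)}{2K}\Big),$$
where $m,v$ are real trigonometric polynomials and $\bar v=0$. With $k=\alpha/\sqrt K$, the limiting operator will be
$$\mathcal H_k=9\partial_y^2+k^2m-3k^4-ikv-\kappa.$$

*Step 1: choice of $m$.* We find $s>0$ and $m$, with $\bar m<0$, such that the following hold at $v=0$.

- The top periodic eigenvalue of $\mathcal H_k$ is negative for $k>0$, except for nondegenerate zero maxima at $k\in s\mathcal K_0$.
- Variations of $(m,v)$ change the values of $\lambda$ and $\partial_k\operatorname{Re}\lambda$ at these points independently.

Put $k=sq$, $Y=s^2y$, $m=s^2\tilde m$ and $v=s^3\tilde v$. Divide the $Y$-circle into equal arcs with centres $Y_a$. On arc $a$ let $\tilde m=h_a-t_a^2(Y-Y_a)^2$. Let $\tilde v=v_a$ on the middle half of this arc and $\tilde v=-v_a$ on the rest.

As $s\to\infty$ with $v=0$, Dirichlet–Neumann bracketing shows that the eigenvalues of $s^{-4}\mathcal H_k$ converge to those of the separate harmonic oscillators, locally uniformly in $q>0$. The top eigenvalue of oscillator $a$ is $q^2h_a-3qt_a-3q^4$. For $(h_a,t_a)=(9a^2,2a^3)$ it equals
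$$-3q(q-a)^2(q+2a).$$
Near $q=a$ it is simple and isolated, so by analyticity the convergence holds with derivatives. Its value and $q$-derivative have Jacobian $3q^2$ with respect to $(h_a,t_a)$. The derivative with respect to $v_a$ tends to $-iq$.

Large $q$ is stable because of the term $-3q^4$. For small $q$, the lowest Neumann eigenvalue of $-9\partial_Y^2+q^2t_a^2(Y-Y_a)^2$ is at least $c_1\min(q,q^2s^4)$, which exceeds $q^2h_a$.

The implicit function theorem now gives the two properties for a fixed large $s$. They survive Fejér approximation of $m$ and of the finitely many variations, after another small adjustment. Stability near $k=0$ is preserved because $\bar m<0$.

*Step 2: short waves.* Put $Q_n=\alpha^2+n^2$ and $P_n=Q_n(\sigma+Q_n)$. The eigenvalue equation for the stream function is $(P+E)\psi=0$, where
$$E_{n,n-l}=i\alpha\hat U_l(Q_{n-l}-l^2)=i\alpha\hat U_l(Q_n-2nl).$$
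Fix a small $\delta>0$, and let $\alpha\ge\delta K$ and $\operatorname{Re}\sigma\ge0$. For $m=v=0$, the operator $(\sigma+Q)^{-1}(P+E)Q^{-1}$ splits into systems of the form (3.4), with $\xi=\alpha/K$ and $\sigma/K^2$ in place of $\sigma$. Each is the identity plus a compact operator, which tends to zero as $\xi+|\sigma|/K^2\to\infty$. By Lemma 3.1 the inverses are uniformly bounded. The functions $m,v$ perturb the operator by $O(1/K)$, so these wavenumbers are stable.

*Step 3: reduction for $\alpha\le\delta K$.* Call $n$ low if $|n|\le K/4$, and high otherwise. The corresponding blocks satisfy
$$\|E_{hl}\|\le C\alpha K^3,\qquad \|P_h^{-1}\|\le CK^{-4},\qquad \|E_{hh}P_h^{-1}\|\le C\alpha/K,$$
and row $n$ of $E_{lh}$ is $O(\alpha K(Q_n+K|n|))$. The parts due to $m$ and $v$ carry additional factors $K^{-1}$ and $K^{-3/2}$. Eliminating the high modes leaves
$$F=Q^{-1}\Big(P+E_{ll}-E_{lh}P_h^{-1}\sum_{j\ge0}(-E_{hh}P_h^{-1})^jE_{hl}\Big).$$
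With the diagonal weight $W_n=|\sigma|+n^2+k^2+k^4$, we claim that
$$F=\sigma+n^2\Big(1+\frac{8\alpha^2}{Q_n}\Big)+3k^4-k^2m+ikv+W\,O\Big(K^{-1/2}+\frac{\alpha^2}{K^2}\Big), \tag{3.7}$$
where $O$ refers to the operator norm on $\ell^2$.

For $m=v=0$, $F$ is diagonal and is given by the continued fractions above, with $\beta=n/K$ and $\tilde\sigma=\sigma/K^2$. Since $\rho_{\pm1}=1+\rho_0\pm2\beta$, Taylor's formula gives
$$\frac{e_1}{D_1}+\frac{e_{-1}}{D_{-1}}=2\rho_0(1-2\rho_0)-16\beta^2+O\big(\rho_0(\xi^4+\beta^2+|\tilde\sigma|)\big).$$
Therefore
$$K^{-2}F=\tilde\sigma+\beta^2(1+8\xi^2/\rho_0)+3\xi^4+O\big(\xi^2(\xi^4+\beta^2+|\tilde\sigma|)\big),$$
in agreement with (3.7).

In the term $j=0$, the paths $n'\to n'\pm K+l'\to n=n'+l+l'$ contribute to $QF$ the amount
$$\frac{\alpha^2}4\hat R_l\hat R_{l'}\sum_\pm(Q_n-2nl\pm2nK)J_\pm,\qquad J_\pm=K^2\,\frac{Q_{n'}-(K\pm l')^2}{P_{n'\pm K+l'}}.$$
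The numbers $J_\pm$ are bounded, and
$$J_\pm=-1+O\Big(\frac{\alpha^2+|\sigma|}{K^2}+\frac{|n|+1}K\Big),\qquad J_+-J_-=O\Big(\frac{|n|+1}K\Big).$$
Also $|n|\le|p|n^2$ and $R^2/2=1+m/K+O(K^{-2})$. The part containing $m$ thus contributes $-k^2m+W\,O(1/K)$ to $F$. Directly, $Q^{-1}E_{ll}=ikv+W\,O(K^{-1/2})$.

Row $n$ of the $j$th term of the series in $F$ is at most $CK(k^2+|n|)(C\alpha/K)^j$. For $j\le1$, a path between low modes has an even number of steps near $\pm K$. The remaining terms containing $m$ or $v$ therefore have two factors $v$ if $j=0$, and at least one if $j=1$. Their sum over all $j$ is
$$O\big(K^{-1}(k^2+|n|)(k+k^2)\big)=W\,O(1/K).$$
This proves (3.7).

*Step 4: conclusion.* By (3.7), $W^{-1}F$ is invertible when $k$ or $|\sigma|$ is large.

Let $k$ be small, and note that $K^{-1/2}\le|p|k$. The block $n\ne0$ of $W^{-1}F$ has a bounded inverse. If the mode $n=0$ is present, its diagonal entry is bounded away from zero because $\bar m<0$ and $\bar v=0$. The rest of its column is $O(k)$, and the rest of its row is $O(1+\|v\|_\infty/k)$. Its Schur complement is therefore nonzero for small $k$ and $v$.

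It remains to take $k>0$ and $\sigma$ in compact sets. Divide row $n$ of $F$ by $\sigma+n^2(1+8\alpha^2/Q_n)+3k^4$, and extend by the identity on the high modes. The result converges in norm to
$$(\sigma-9\partial_y^2+3k^4)^{-1}(\lambda-\mathcal H_k).$$
The same estimates hold in small complex neighbourhoods of all parameters. Hence the eigenvalues converge with multiplicities, and simple ones converge with derivatives.

Only finitely many cosets for $n$ occur. For a nonzero coset, the top eigenvalue of the Hill operator at $v=0$ lies strictly below the periodic one, so that coset is stable.

Choose $S\in|p|\mathbb Z$ with $S/\sqrt K\to s$. By Step 1 and the implicit function theorem, an $o(1)$ change of $(m,v)$ gives $\lambda=\partial_k\operatorname{Re}\lambda=0$ at every $\alpha\in S\mathcal K_0$. Strict concavity near these points gives (i), and Step 1 gives (ii). ∎

## 4. Bifurcation analysis

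A smooth vector field in finite dimensions has *property $(H_d)$* if it has a uniformly hyperbolic attractor with a $d$-dimensional unstable bundle. We use three classical results.

**Theorem 4.1** ([12], [8], [10], respectively).

*(a) Property $(H_d)$ persists under perturbations that are $C^1$-small near the attractor.*

*(b) Consider $x'=f(x,y)$, $\delta y'=h(x,y)+O(\delta)$. Suppose that $h$ vanishes on a graph $y=y(x)$, along which $\partial_yh$ has its spectrum in the open left half-plane. Over any compact set and for small $\delta>0$, there is an exponentially attracting, locally invariant manifold on which the vector field is $C^1$-close to $f(x,y(x))$.*

*(c) Near an equilibrium with no unstable spectrum there is an exponentially attracting local centre manifold, of any finite smoothness in the variables and parameters. It can be chosen to respect a compact linear symmetry group.*

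Let $U$ be as in Theorem 3.1, with $S>\sqrt\kappa$. For $\alpha\in\pm\mathcal K$, put $D=\partial_y^2-\alpha^2$ and
$$\mathcal L_\alpha\psi=(\kappa+i\alpha U-\nu D)D\psi-i\alpha U''\psi.$$
The critical eigenfunction is $w_\alpha=e^{i\alpha x}D\psi_\alpha$, where $\mathcal L_\alpha\psi_\alpha=0$. The transposed eigenfunction is $w_\alpha^*=e^{-i\alpha x}\phi_\alpha$, where $\mathcal L_\alpha^t\phi_\alpha=0$. We require $\int w_\alpha w^*_\alpha=1$ and $w_{-\alpha}=\bar w_\alpha$. When $\beta$, $\gamma$ and $\beta+\gamma$ belong to $\pm\mathcal K$, define
$$C_{\beta,\gamma}=-\tfrac12\int\big(B(w_\beta,w_\gamma)+B(w_\gamma,w_\beta)\big)w^*_{\beta+\gamma}.$$

**Lemma 4.1.** *Among the profiles satisfying (i) and (ii) of Theorem 3.1, the arrays $(C_{\beta,\gamma})$, indexed by unordered pairs with $\beta+\gamma\in\mathcal K$, fill a set with nonempty interior.*

*Proof.* The differentials of the $\lambda_\alpha$ have smooth densities. So (ii) still holds for variations vanishing on a sufficiently short interval $I$. After any small perturbation, we use these variations to restore (i).

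*Preparation for $\nu=0$.* By a small smooth perturbation, make $U$ affine and nonconstant on an interval $I$ where it was constant. On $I$, both $\psi_\alpha$ and $\tilde\psi_\alpha=(1+i\alpha U)\phi_\alpha$ are nonzero combinations of $e^{\pm\alpha y}$.

We may assume that $\psi_\alpha$ contains both exponentials. Indeed, suppose that it equals $e^{ay}$, with $a=\pm\alpha$. Add to $U$ a small multiple of a function $f$ supported in the middle third of $I$. Across this third, the Wronskian of $\psi_\alpha$ and $e^{ay}$ changes at first order by a nonzero multiple of $\int f''e^{2ay}/(1+i\alpha U)$. This is nonzero for suitable $f$. Replace $I$ by an outer third on which the Wronskian is nonzero, and treat the wavenumbers in turn.

*Preparation for $\nu=1$.* In the velocity formulation the eigenvalues depend smoothly on $U\in L^\infty$. We may therefore make $U$ equal to a constant $u$ on $I$, with $u$ outside any given countable set. On $I$ the symbol of $\mathcal L_\alpha$ is
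$$P_\alpha(r)=(r_\alpha^2-r^2)(r^2-\alpha^2),\qquad r_\alpha^2=\alpha^2+\kappa+i\alpha u.$$
The functions $r_\alpha(u)$, $\alpha\in\pm\mathcal K$, have distinct branch points. So we can choose $u$ such that no nontrivial integer combination of them lies in $|p|\mathbb Z$.

We may assume that $\psi_\alpha$ and $\phi_\alpha$ each contain one of the exponentials $e^{\pm r_\alpha y}$. Suppose that $D\psi_\alpha=0$ on $I$, and perturb by $f$ as above. If $D\psi_\alpha$ remained zero on both outer thirds, we would have $\int f''\psi_\alpha e^{r_\alpha y}=0$, which fails for suitable $f$. For $\phi_\alpha$ the corresponding integral is $\int f'\phi_\alpha'e^{r_\alpha y}$.

*Variations supported in $I$.* Normalize each $\psi_\alpha$ by its value at a point outside $I$. Consider the real variations $f\in C_c^\infty(I)$ for which the linearized equations for all $\psi_\alpha,\phi_\alpha$ have solutions supported in $I$ and preserving $\int w_\alpha w_\alpha^*$. This imposes finitely many moment conditions on $f$, and the eigenvalues then have zero variation. By (ii), it suffices to show that the variations of the $C_{\beta,\gamma}$ and their conjugates $C_{-\beta,-\gamma}$ are linearly independent modulo these conditions.

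*Independence for $\nu=0$.* We take densities with respect to $f''$. The moment conditions have densities
$$1,\qquad y,\qquad \frac{e^{ay}}{1+i\alpha U}\quad(a=0,\pm2\alpha),\qquad \frac{\psi_\alpha\tilde\psi_\alpha}{(1+i\alpha U)^2}.$$
On $I$ we have $D\psi_\beta=0$, with variation $i\beta f''\psi_\beta/(1+i\beta U)$. Let $\alpha=\beta+\gamma$. After one integration by parts, the density of $C_{\beta,\gamma}$ is a nonzero constant times
$$\frac{\psi_\beta\psi_\gamma\tilde\psi_\alpha}{(1+i\alpha U)^2}\Big(\frac1{1+i\beta U}+\frac1{1+i\gamma U}\Big),$$
plus exponentials multiplied by rational functions with simple poles. At the zero of $1+i\alpha U$, the bracket equals $\alpha^2/(\beta\gamma)\ne0$.

Distinct exponentials are independent over the rational functions. Comparing double poles, a linear relation among the densities gives one among $\psi_\alpha$ and the products $\psi_\beta\psi_\gamma$ with $\beta+\gamma=\alpha$. But the exponent $\beta-\gamma$ occurs in $\psi_\beta\psi_\gamma$ and in none of the others. The relation is therefore trivial.

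*Independence for $\nu=1$.* All densities are exponential polynomials. The exponents in the moment conditions are sums of two roots of the symbols. Let $\alpha=\beta+\gamma$. Choose exponents $r_1=\pm r_\beta$, $r_2=\pm r_\gamma$, $r_3=\pm r_\alpha$ present in $\psi_\beta,\psi_\gamma,\phi_\alpha$, with $r_1=r_2$ if $\beta=\gamma$. By the choice of $u$, the exponent $s=r_1+r_2+r_3$ can occur only in the density of $C_{\beta,\gamma}$.

Put $V(a,b)=(\beta b-\gamma a)(b^2-\gamma^2-a^2+\beta^2)$. Test the three linearized equations against exponentials. The coefficient of $e^{sy}$ is a nonzero multiple of
$$\begin{aligned}M={}&\frac{\beta(r_1^2-\beta^2-s^2)V(-r_2-r_3,r_2)}{P_\beta(r_2+r_3)}+\frac{\gamma(r_2^2-\gamma^2-s^2)V(r_1,-r_1-r_3)}{P_\gamma(r_1+r_3)}\\&+\frac{\alpha((r_1+r_2)^2-\alpha^2-s^2)V(r_1,r_2)}{P_\alpha(r_1+r_2)}.\end{aligned}$$
As $u\to\infty$, we have $r_j/\sqrt{iu}\to t_j$ with $(t_1^2,t_2^2,t_3^2)=(\beta,\gamma,\alpha)$. Then $-2M/(\alpha\sqrt{iu})$ tends to
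$$\begin{aligned}&(t_3-t_2)(2t_1+t_2+t_3)(2t_2+t_3)+(t_3-t_1)(t_1+2t_2+t_3)(2t_1+t_3)\\&\qquad+\frac{t_3(2t_1+2t_2+t_3)(t_1-t_2)^2}{t_1+t_2}.\end{aligned}$$
Since $t_3^2=t_1^2+t_2^2$, the part odd in $t_3$ equals $3t_3^3\ne0$. Continuation around the branch point of $r_\alpha$ changes only the sign of $r_3$. Hence $M$ is not identically zero in $u$ for any choice of signs, and we exclude its zeros when choosing $u$. This proves independence. ∎

We now take
$$\mathcal K_0=\{a_i,\,2a_i,\,3a_i:\ 1\le i\le N\}\cup\{a_i\pm a_j:\ 1\le j<i\le N\},\qquad a_i=10^i.$$
The amplitude equations are
$$z_\alpha'=\mu_\alpha z_\alpha+\sum_{\beta+\gamma=\alpha}C_{\beta,\gamma}z_\beta z_\gamma,\qquad z_{-\alpha}=\bar z_\alpha. \tag{4.1}$$
Every relation $\beta+\gamma=\alpha$ holds identically in the $a_i$, because its coefficients have modulus at most nine. Thus (4.1) is equivariant under a torus $\mathbb T^N$, which contains the translations in $x$.

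**Lemma 4.2.** *For every $d$ there is $N$ with the following property. For an open dense set of arrays $(C_{\beta,\gamma})$, one can choose $\mu\in\mathbb C^{\mathcal K}$ so that (4.1) has a $\mathbb T^N$-invariant attractor $\Lambda_0$. Over $\Lambda_0$ there is a continuous splitting $E^u\oplus E^{cs}$, invariant under the flow and the torus, with $\dim E^u=d$. For some $\chi>0$, vectors in $E^u$ grow at least like $e^{2\chi t}$, and vectors in $E^{cs}$ at most like $e^{\chi t}$.*

*Proof.* We first find a system
$$x_i'=x_i^2+(Mx)_i+m_i,\qquad x\in\mathbb R^N, \tag{4.2}$$
with property $(H_d)$.

Embed in Euclidean space the suspension of a product of $d$ hyperbolic automorphisms of the two-torus. Extend its vector field with strong normal contraction, and approximate it by a polynomial field in variables $\xi$. Replace each monomial $\xi^{\mathbf n}$ of degree at least two by a fast variable satisfying
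$$\delta y_{\mathbf n}'=-y_{\mathbf n}+\xi_iy_{\mathbf n-e_i},\qquad y_{e_i}=\xi_i,$$
for some $i$ with $n_i>0$. By Theorem 4.1(a, b), this gives a quadratic field $G_2+G_1$ with $(H_d)$. Here $G_2$ is homogeneous of degree two and $G_1$ is affine.

Choose linear forms $l_1,\dots,l_N$ which, as points of the dual space, determine every polynomial of degree at most two. Put $J\xi=(l_i(\xi))_i$. The vector coefficients of $J\xi$ and $(l_i(\xi)^2)_i$ are then linearly independent. So there is a linear map $P$ with $PJ=1$ and $P(l_i(\xi)^2)_i=G_2(\xi)$. The system
$$x'=(x_i^2)_i+JG_1(Px)-\delta^{-1}(1-JP)x$$
has the form (4.2), and it has $(H_d)$ for small $\delta$. Changing the signs of the $x_i$ allows arbitrary signs in front of the squares.

Now consider (4.1). In subscripts, write $i$, $2i$, $i\pm j$ for $Sa_i$, $2Sa_i$, $S(a_i\pm a_j)$. Take the $\mu_i$ real and small. For all other modes put $\mu_\alpha=-1/\zeta_\alpha$ with $\operatorname{Re}\zeta_\alpha>0$. To leading order on the centre manifold,
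$$z_{2i}=\zeta_{2i}C_{i,i}z_i^2,\qquad z_{i\pm j}=2\zeta_{i\pm j}C_{i,\pm j}z_iz_{\pm j},\qquad z_{3i}=2\zeta_{3i}C_{i,2i}z_iz_{2i}.$$
By equivariance, the quantities $\rho_i=|z_i|^2$ satisfy a closed system. Where they are small and comparable, it reads
$$\rho_i'=2\rho_i\big[\mu_i+(A\rho)_i+\operatorname{Re}(\zeta_{3i}E_i)\rho_i^2+b_i(\rho)+O(|\rho|^3+|\rho|\max_j|\mu_j|)\big]. \tag{4.3}$$
The $b_i$ are quadratic forms independent of the $\zeta_{3j}$, and
$$A_{ii}=2\operatorname{Re}(\zeta_{2i}C_{i,i}C_{2i,-i}),$$
$$(A_{ij},A_{ji})=4\sum_\pm\operatorname{Re}\big[\zeta_{i\pm j}C_{i,\pm j}\,(C_{i\pm j,\mp j},\,C_{i\pm j,-i})\big]\qquad(i>j),$$
$$E_i=4C_{i,2i}\big(C_{3i,-2i}|\zeta_{2i}C_{i,i}|^2+2\zeta_{2i}^2C_{i,i}C_{2i,-i}C_{3i,-i}\big).$$

Fix $\operatorname{Re}\zeta_{2i}=\operatorname{Re}\zeta_{i\pm j}=1$. For an open dense set of arrays, the affine map from the imaginary parts of these parameters to $A$ is bijective. Moreover, $E_i\ne0$ at the parameters giving $A=0$, since $C_{3i,-2i}$ does not enter $A$. For any $\Gamma>0$ we can then arrange $\operatorname{Re}(\zeta_{3i}E_i)=\pm\Gamma$, with signs independent of $\Gamma$.

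Put $\rho=\delta\tilde\rho$, $A=\delta\Gamma\tilde A$ and $\mu_i=\delta^2\Gamma\tilde\mu_i$. Take $\Gamma$ large and then $\delta$ small. After rescaling time, (4.3) is arbitrarily $C^1$-close, on compact subsets of the positive orthant, to
$$\tilde\rho_i'=\tilde\rho_i\big(\tilde\mu_i+(\tilde A\tilde\rho)_i\pm\tilde\rho_i^2\big),$$
with arbitrary $\tilde\mu$ and $\tilde A$. Put $\tilde\rho_i=1+\delta_1x_i$, and choose $\tilde\mu,\tilde A$ so that the bracket equals $\delta_1^2(\pm x_i^2+(Mx)_i+m_i)$. For small $\delta_1$, fixed before $\Gamma$, this system has $(H_d)$. Hence so does (4.3).

Let $\Lambda_0$ be the torus bundle over its attractor. The linearized flow over $\Lambda_0$ is block triangular. Its blocks are the linearization of (4.3), an isometry along the torus, and a contraction normal to the centre manifold. It therefore has an exponential dichotomy at every small positive rate, with unstable dimension $d$. The splitting is unique, hence torus-invariant. ∎

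**Proof of Theorem 1.1.** Fix $d$, a vector $c\ne0$ of rational direction, and a smooth $Z$ with $\Pi Z=0$. Choose $U_0$ and $\mu$ by Theorem 3.1 and Lemmas 4.1 and 4.2. Put $\eta=\varepsilon^{1/3}$. By Theorem 3.1(ii), there is $U_\varepsilon=U_0+O(\eta)$ with $\lambda_\alpha=\eta\mu_\alpha$. We show that, for small $\varepsilon$, every forcing satisfying (2.1) has the required attractor.

*First, we compare (2.2) with (4.1).* Using the eigenfunctions of $U_\varepsilon$, write
$$w=\eta\Big(\sum_{\alpha\in\pm\mathcal K}z_\alpha w_\alpha+\theta\Big),\qquad \int\theta w_\alpha^*=0,\qquad |w|_\eta=|z|+\|\theta\|_0.$$
Let $\pi_z$ be the projection onto $E^u$ along $E^{cs}$, extended continuously and equivariantly to a neighbourhood of $\Lambda_0$. It defines the cone $|(1-\pi_z)\xi|\le|\pi_z\xi|$.

Choose $T$ so large that, over $\Lambda_0$, the time-$T$ map $\Phi$ of (4.1) halves the aperture of these cones and expands $|\pi_z\xi|$ by a factor four. Take a small compact torus-invariant neighbourhood $\mathcal V$ of $\Lambda_0$ with $\Phi(\mathcal V)\subset\operatorname{int}\mathcal V$. Put
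$$\mathcal N=\{w:\ z\in\mathcal V,\ \|\theta\|_0\le1,\ \|w\|_2\le R\}.$$

Let $w(0)\in\mathcal N$ and $0\le\tau\le T/\eta$. While $|w|_\eta$ remains bounded, Lemma 2.1 gives $\|w\|_{3/2}=O(\eta^{1/4})$. Lemma 2.2 therefore applies to differences of solutions. By (2.3), it also applies to $w$ itself, with $w_2=0$ and an error $O(\varepsilon)$ on bounded time intervals.

The semigroup $e^{\tau L_0}$ is bounded, and it decays exponentially on the complement of its kernel. Hence, for any $\delta>0$, there is $\tau_0$ such that, for small $\varepsilon$,
$$\begin{aligned}|w(\tau)|_\eta&\le C|w(0)|_\eta+O(\eta^2)&&(\tau\le\tau_0),\\ \|\theta(\tau)\|_0&\le\delta\,|w(\tau-\tau_0)|_\eta+O(\eta^2)&&(\tau\ge\tau_0).\end{aligned} \tag{4.4}$$
Here $C$ is independent of $\tau_0$. The same bounds hold for differences, without the terms $O(\eta^2)$.

Test (2.2) against $w_\alpha^*$, and use $|\int B(a,b)w_\alpha^*|\le C\|a\|_0\|b\|_0$. In the time $\eta\tau$, the vector $z$ satisfies (4.1) up to $O(\eta+\|\theta\|_0)$ and the terms containing $Z_\varepsilon$ or $r_\varepsilon$. We integrate the latter by parts in time, using (2.3) and the boundedness of $\partial_\tau w$ in $H^{-2}$. Their total contribution to $z$ is $O(\varepsilon/\eta^2)=O(\eta)$. For a difference $q$ it is $O(\varepsilon/\eta)\sup|q|_\eta$.

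Gronwall's inequality and (4.4) now keep $|w|_\eta$ bounded up to $\tau=T/\eta$. They also give, at that time and with a new arbitrarily small $\delta$,
$$|z-\Phi(z(0))|+\|\theta\|_0\le\delta, \tag{4.5}$$
and, for two solutions with difference $q$,
$$\big|z_1-z_2-D\Phi(z_1(0))(z_1(0)-z_2(0))\big|+\|\theta_1-\theta_2\|_0\le(\delta+C|q(0)|_\eta)\,|q(0)|_\eta. \tag{4.6}$$

*Next, we construct the attractor and the discs.* Let $\mathcal S$ be the time-$T/(\eta\varepsilon)$ map of the autonomous equation (1.1), in the variable $\omega/\varepsilon-Z-\Omega$. It is the solution map just estimated, followed by a translation in $x$. That translation preserves $\mathcal N$, the norms and the family of cones.

By (4.5) and Lemma 2.1, $\mathcal S$ maps $\mathcal N$ into its interior, at a positive distance from the boundary. Lemma 2.1 then holds for all positive times and gives asymptotic compactness in $H^2$. The omega-limit set $\Lambda\subset\operatorname{int}\mathcal N$ of $\mathcal N$ is therefore an attractor [18, Chapter I].

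For $w\in\mathcal N$, let $\pi_w$ act by $\pi_z$ on the critical modes and by zero on $\theta$. By (4.5) and (4.6), there is $r_0>0$ with the following property. Let $w_1,w_2\in\mathcal N$ be within $2r_0$ of $w$ in the norm $|\cdot|_\eta$, with $w_1-w_2$ in the cone at $w$. Then $\mathcal Sw_1-\mathcal Sw_2$ lies in the cone at $\mathcal Sw$, and
$$|\pi_{\mathcal Sw}(\mathcal Sw_1-\mathcal Sw_2)|\ge2|\pi_w(w_1-w_2)|.$$

A *disc of radius $s$ at $w$* means a graph in $\mathcal N$, through $w$, over the ball of radius $s$ in the range of $\pi_w$, with all its secants in the cone at $w$. If $s\le r_0$, invariance of domain shows that its image contains a disc of radius $2s$ at $\mathcal Sw$.

Let $\Lambda'\subset\Lambda$ be a stable set. Take a flat disc at one of its points, with very small $H^2$ diameter. By stability, all its iterates stay as close to $\Lambda'$ as we wish. One of them contains a disc of radius $r_0$. These discs are uniformly Lipschitz in $L^2$, so the Arzelà–Ascoli theorem gives a limiting disc of radius $r_0$ inside $\Lambda'$. The $L^2$ and $H^2$ topologies agree on this compact set. Thus $\Lambda'$ contains a topological disc of dimension $d$.

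*Finally, we vary the forcing.* Let $\mathcal G_d$ be the interior of the set of forcings for which the asserted attractor exists for some $\varepsilon<1/d$.

Given $(c_0,g_0)$, choose $c\ne0$ close to $c_0$, with rational direction and $|p|$ large. The nonzero frequencies of $\Pi g_0$ have length at least $|p|$, so $\Pi g_0$ is small in $C^\infty$. The equation
$$c\cdot\nabla Z=g_0-\Pi g_0,\qquad \Pi Z=0,$$
has a smooth solution, since its divisors are at least $|c|/|p|$ in modulus.

For small $\varepsilon$, we have shown that the open set (2.1) lies in $\mathcal G_d$. Its centre $(c,\,g_0-\Pi g_0-\varepsilon\Pi G)$ can be made arbitrarily close to $(c_0,g_0)$. Hence $\mathcal G_d$ is open and dense, and $\bigcap_d\mathcal G_d$ is the required residual set. ∎
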